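\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\kil}{\mathfrak k}

\newcommand{\SDiff}{\operatorname{SDiff}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\supp}{\operatorname{supp}}
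\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Waves, Stresses, and Two-Generation for Incompressible Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every open subset of every closed connected oriented Riemannian manifold
of dimension $n\ge2$, we find two smooth forces that control an
incompressible fluid filling the manifold.  By varying their two amplitudes
one can approximate, in any given time and in the $C^\infty$ topology, both
a prescribed velocity and a prescribed rearrangement of the particles.
Restrictions arise only when the manifold has Killing fields.  The same two
forces serve for the Euler equations and for every viscosity.  On $\T^2$ and
$\T^3$ this answers Agrachev's question on the existence of a localized
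finite-dimensional control space.  We also prove that the Navier--Stokes
equations on $\T^2$ are exponentially mixing, for every positive viscosity,
when driven by a single Brownian motion through one generic force supported
in a small disc.

The proof hides short waves in one vector field and recovers them with
polynomials in the linearized Euler operator.  The quadratic interactions of
these waves produce every stress supported in a small region.  Potential
flows then carry the waves, and with them the stresses, over the rest of the
manifold.
\end{abstract}

\section{Introduction}

A motion of an incompressible fluid is a path of volume-preserving
diffeomorphisms.  DeTurck \cite{DeTurck} exhibited two divergence-free
fields on $S^n$ whose flows generate a dense subgroup of $\SDiff_0(S^n)$.
Thus two fields suffice to rearrange the fluid if its velocity may be
dictated at every point.  An actual fluid is moved by forces, usually
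applied in a small region, and its velocity is then determined by the Euler
or Navier--Stokes equations.  It was for this dynamical problem that
Agrachev and Sarychev introduced their finite families of spherical
harmonics \cite{AS2008}.  We prove a two-generation theorem for the
dynamical problem, on an arbitrary closed manifold and with forces of
arbitrarily small support.

Let $M$ be a closed connected oriented Riemannian manifold of dimension
$n\ge2$.  Write $\calV$ for the space of smooth divergence-free vector
fields and $P=I-\nabla\Delta^{-1}\diver$ for the $L^2$-orthogonal projection
onto $\calV$.  Let $\Def u$ be the symmetric part of $\nabla u$, and put
$$
  B(u,v)=\tfrac12P(\nabla_uv+\nabla_vu),
  \qquad
  Lu=2P\diver\Def u .
$$
On the flat torus $\T^n=(\R/2\pi\Z)^n$, the operator $L$ is the Laplacian.
Given smooth vector fields $f_1,\ldots,f_m$ and a viscosity $\nu\ge0$, the
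velocity $u$ and the configuration $\Phi$ of the fluid obey
\begin{equation}\label{eq:NS}
  \partial_tu+B(u,u)=\nu Lu+\sum_{j=1}^m c_j(t)Pf_j,
  \qquad
  \partial_t\Phi=u\circ\Phi .
\end{equation}
The controls $c_j$ will be real step functions.

Symmetries of $M$ give conservation laws.  Let $\kil$ be the space of
Killing fields and $\calV_0$ its $L^2$-orthogonal complement in $\calV$.
Since $B(u,u)=P\diver(u\otimes u)$, both $B$ and $L$ take values in
$\calV_0$.  Let $\SDiff_0(M)$ be the group of time-one maps of smooth
time-dependent fields in $\calV$.  Let $\calG\subset\SDiff_0(M)$ consist of
those maps that come from fields $L^2$-orthogonal to every parallel field.
If $M$ has no Killing fields, then $\calV_0=\calV$ and $\calG=\SDiff_0(M)$.
On a round sphere $\calG$ is still all of $\SDiff_0(S^n)$.  On $\T^n$ the
two conditions say that the mean velocity is zero and that the center of
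mass does not move.

Here is the main theorem.

\begin{theorem}\label{thm:main}
Let $\omega\subset M$ be a nonempty open set.
\begin{enumerate}[label=\textup{(\alph*)}]
\item
There are two smooth vector fields $f_1,f_2$, supported in $\omega$, with
the following property.  Let $\nu\ge0$, $t_1>0$, $u_0,u_1\in\calV_0$ and
$\Theta\in\calG$.  Let $\calN$ be a $C^\infty$ neighborhood of
$(\Theta,u_1)$, and let $E\subset\calV_0$ be a finite-dimensional subspace.
Then there are controls for which the solution of \eqref{eq:NS} starting at
$(\id,u_0)$ stays smooth on $[0,t_1]$ and satisfies
$$
  \bigl(\Phi(t_1),u(t_1)\bigr)\in\calN,
  \qquad
  u(t_1)-u_1\perp E .
$$
\item
If $M=\T^2$ or $\T^3$, the two fields can be chosen divergence-free and of
mean zero.
\item
With $2+\dim\kil$ fields supported in $\omega$, statement \textup{(a)} holds
with $\calV$ and $\SDiff_0(M)$ in place of $\calV_0$ and $\calG$.
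\end{enumerate}
\end{theorem}

Agrachev \cite{Agrachev} asked whether the Navier--Stokes equations on
$\T^2$ and $\T^3$ are approximately controllable, or controllable in
finite-dimensional projections, by a finite-dimensional space of forces that
is supported in a given open set and is independent of the viscosity.
Part~(b) gives both properties with a space of dimension two.  A restriction
on the mean is unavoidable there, because a divergence-free field supported
in a small ball has mean zero.  Likewise, the conservation laws show that
part~(c) requires at least $\dim\kil$ forces.

For random forcing one field is enough.  Let $H$ be the space of mean-zero
divergence-free $H^1$ fields on $\T^2$, with norm $|u|=\|\curl u\|_{L^2}$.
Throughout, \emph{generic} means belonging to a countable intersection of
open dense sets in the $C^\infty$ topology.

\begin{theorem}\label{thm:mixing}
Let $U\subset\T^2$ be a disc, and let $f$ be a generic smooth
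divergence-free field supported in $\overline U$.  Let $W$ be a real
Brownian motion.  For every $\nu>0$ the equation
\begin{equation}\label{eq:SNS}
  du+B(u,u)\,dt=\nu\Delta u\,dt+f\,dW
\end{equation}
has a unique stationary measure $\mu$ on $H$.  There are $C,\gamma,\eta>0$
such that
$$
  \Bigl|\E\,\phi(u(t))-\int\phi\,d\mu\Bigr|
  \le Ce^{-\gamma t}e^{\eta|u_0|^2}
  \bigl(\|\phi\|_\infty+\|D\phi\|_\infty\bigr)
$$
for every initial condition $u_0\in H$, every $t\ge0$, and every bounded
$C^1$ function $\phi$ on $H$ with bounded derivative.
\end{theorem}

The forces in both theorems come from Baire's theorem, and we give no closed
formula for them.  We do not know whether one force suffices in
Theorem~\ref{thm:main}.

Both theorems rest on one local statement about the product $B$.  For
$X,v\in\calV$ put
$$
  T_X=2B(X,\cdot\,),
  \qquad
  \calK(X,v)=\Span\{v,T_Xv,T_X^2v,\ldots\}.
$$
Thus $T_X$ is the Euler operator linearized at $X$.  For a subspace
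$\calK\subset\calV$, let $\calQ(\calK)$ be the closed convex cone generated
by the fields $B(v,v)$ with $v\in\calK$.  A \emph{stress} is a smooth
symmetric contravariant two-tensor.  For an open set $V\subset M$ put
$$
  \calR_V=\{P\diver R: R\text{ is a stress with compact support in }V\}.
$$

\begin{proposition}\label{prop:local}
Let $U\subset M$ be a coordinate ball.  Let $\calE$ be either the space of
all smooth fields supported in $\overline U$ or its divergence-free
subspace.  Write $U_X=\{x\in U:X(x)\ne0\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item
For generic $f\in\calE$, the field $X=Pf$ satisfies
$\calR_{U_X}\subset\calQ(\calK(X,X))$.
\item
For fixed $X\in\calV$ and generic $f\in\calE$, we have
$\calR_{U_X}\subset\calQ(\calK(X,Pf))$.
\end{enumerate}
\end{proposition}

In \cite{DeTurck}, the components of a generator are separated by
polynomials in a Casimir operator.  A general manifold has no such operator,
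but short waves are approximate eigenvectors of $T_X$ with large
eigenvalues.  A wave of very small amplitude can therefore be added to $f$
and afterwards extracted by a polynomial in $T_X$.

Products alone cannot go beyond $\overline U$, since the fields whose
vorticity is supported there are closed under $B$.  To leave the ball we use
the group $e^{-tT_X}$ as well as its generator.  In Section~\ref{sec:fast}
we define the space $\calF$ of \emph{fast directions}, along which the
velocity can be changed almost instantly while the particles end nearly
where they began.

\begin{proposition}\label{prop:global}
There are smooth fields $f_1,f_2$ supported in $\omega$ such that
$\calV_0\subset\calF$ for every $\nu\ge0$.  On $\T^2$ and $\T^3$ they can be
chosen divergence-free and of mean zero.
\end{proposition}

Earlier controllability results for these equations use either finitely many
forces spread over the whole domain \cite{AS2006,AS2008,Shirikyan2006} or
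infinitely many localized ones \cite{CoronFursikov,FursikovImanuvilov}.  The
closest results known to us are those of Nersesyan and Rissel
\cite{NersesyanRissel} and of Rissel \cite{Rissel} on $\T^2$.
Theorem~\ref{thm:mixing} is a counterpart of the theorem of Hairer and
Mattingly \cite{HM2006,HM2008}, in which the noise acts on several Fourier
modes.  Section~\ref{sec:related} gives a fuller comparison.

Sections~\ref{sec:waves} and \ref{sec:filter} prove
Proposition~\ref{prop:local}, and Sections~\ref{sec:fast} and
\ref{sec:global} prove Proposition~\ref{prop:global}.
Theorem~\ref{thm:main} follows in Section~\ref{sec:diffeo}.
Section~\ref{sec:noise} deduces Theorem~\ref{thm:mixing} directly from
Proposition~\ref{prop:local}.

\section{Stresses and waves}\label{sec:waves}

We identify a continuous linear functional $\ell$ on $\calV$ with the
divergence-free distributional vector field $\psi=\ell\circ P$.  For a
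stress $R$,
$$
  \ell(P\diver R)=-\langle\Def\psi,R\rangle .
$$
So $\psi$ annihilates $\calR_V$ exactly when $\Def\psi=0$ on $V$.  By
elliptic regularity, $\psi$ is then a smooth Killing field on $V$.

The first lemma says that positive stresses already produce the effect of
all stresses.

\begin{lemma}\label{lem:stress}
Cover an open set $V$ by coordinate patches contained in $V$.  In each patch
choose a dense set of fields $Y$ with constant coefficients.  Then $\calR_V$
lies in the closed convex cone generated by the fields
$P\diver(a\otimes a)$, where $a=\chi Y$ and $\chi$ is a smooth function with
compact support in the corresponding patch.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem it is enough to show that a functional $\psi$
which is nonpositive on the cone annihilates $\calR_V$.  In a patch we have
$\langle\Def\psi(Y,Y),\chi^2\rangle\ge0$, first for the chosen $Y$ and then,
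by continuity, for all constant $Y$.  Every nonnegative test function is a
limit of squares of test functions.  Hence $\Def\psi$ is a measure with
values in the positive semidefinite forms.  Its trace is $\diver\psi=0$, so
it vanishes on the patch.
\end{proof}

For a family of complex vector fields depending on $\lambda\ge1$, we write
$$
  v_\lambda=O(\lambda^{-m})
  \qquad\text{if}\qquad
  \|v_\lambda\|_{H^k}\le C_k\lambda^{k-m}\quad\text{for every }k\ge0 .
$$
A \emph{phase} is a smooth real function $\varphi$ without critical points
on an open subset of $M$.  A \emph{wave} with phase $\varphi$ is a family
such that
$$
  w_\lambda=e^{i\lambda\varphi}\sum_{j<m}\lambda^{-j}a^{(j)}+O(\lambda^{-m})
  \qquad\text{for every }m,
$$
where the smooth fields $a^{(j)}$ are supported in a fixed compact subset of
the domain of $\varphi$.  We call $a^{(0)}$ its \emph{amplitude}.  The
amplitude of a divergence-free wave satisfies $d\varphi(a^{(0)})=0$.

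A classical pseudodifferential operator $A$ of order zero takes a wave with
amplitude $a$ to a wave with the same phase and amplitude
$\sigma_A(x,d\varphi)a$, where $\sigma_A$ is the principal symbol.  The
higher coefficients are given by differential operators, and the expansion
is uniform in smooth compact families.  This is the standard stationary
phase expansion \cite[Ch.~VIII, \S7]{TaylorPsi}.

Call $(\varphi,a)$ \emph{admissible} if $a$ is a real smooth field with
compact support in the domain of the phase $\varphi$ and $d\varphi(a)=0$.
For such a pair put
\begin{equation}\label{eq:wpm}
  w_\lambda^\pm
  =\frac1{i\lambda}\diver\Bigl(e^{i\lambda\varphi}\,
   \frac{a\otimes\nabla\varphi\pm\nabla\varphi\otimes a}{|\nabla\varphi|^2}\Bigr),
\end{equation}
the divergence being taken in the second index.  The families $w^-_\lambda$
and $Pw^+_\lambda$ are both divergence-free waves with amplitude $a$.  The
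first is supported in $\supp a$.  The real and imaginary parts of the second
belong to $\calR_V$ whenever $\supp a\subset V$.

Since the Lie bracket of divergence-free fields is divergence-free,
\begin{equation}\label{eq:T}
  T_Xv=\nabla_Xv+A_Xv,
  \qquad
  A_Xv=(2P-I)\nabla_vX .
\end{equation}
We use this formula to define $T_X$ on all vector fields.  The operator
$A_X$ has order zero and a real principal symbol.  Thus $T_X$ is a bounded
perturbation of a transport operator, and it generates a group $e^{-tT_X}$
on every $H^k$.  This group preserves $\calV$, because
$\diver T_Xv=X(\diver v)$.

\begin{lemma}\label{lem:waves}
Let $X\in\calV$, and let $w_\lambda$ be a wave with phase $\varphi$ and
amplitude $a$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item
$\lambda^{-1}T_Xw_\lambda$ is a wave with phase $\varphi$ and amplitude
$i(X\varphi)a$.
\item
$e^{-tT_X}w_\lambda$ is a wave with phase
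$\varphi_t=\varphi\circ\exp(-tX)$.  Its amplitude solves
\begin{equation}\label{eq:amp}
  \bigl(\partial_t+\nabla_X+\sigma_{A_X}(x,d\varphi_t)\bigr)a_t=0,
  \qquad a_0=a,
\end{equation}
which is a real linear ordinary differential equation along the orbits of
$X$.
\item
Suppose that $a$ is real, $k>n/2$ and $N>2k+2$.  If
$z_\lambda=w_\lambda+O(\lambda^{-N})$ is divergence-free, then
$$
  B(\Re z_\lambda,\Re z_\lambda)+B(\Im z_\lambda,\Im z_\lambda)
  \longrightarrow P\diver(a\otimes a)
  \qquad\text{in }H^k .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:T}.

For (ii), substitute $e^{i\lambda\varphi_t}\sum_{j<m}\lambda^{-j}a_t^{(j)}$
into $\partial_t+T_X$.  The term of order $\lambda$ vanishes because
$\partial_t\varphi_t+X\varphi_t=0$.  The term of order $\lambda^{-j}$
vanishes if $a_t^{(j)}$ solves \eqref{eq:amp} with a right-hand side
determined locally by the earlier coefficients.  Solve these equations in
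turn, with the initial values supplied by $w_\lambda$.  The remaining error
in the equation is $O(\lambda^{-m})$, uniformly for bounded $t$.  Duhamel's
formula in each $H^k$ shows that the error in the solution is also
$O(\lambda^{-m})$.

For (iii), write $z_\lambda=e^{i\lambda\varphi}a_\lambda+O(\lambda^{-N})$
with $a_\lambda\to a$ in $C^\infty$.  The expression in question equals
$P\diver\Re(z_\lambda\otimes\overline{z_\lambda})$.  The tensor
$z_\lambda\otimes\overline{z_\lambda}$ differs from
$a_\lambda\otimes\overline{a_\lambda}$ by at most $C\lambda^{2k+2-N}$ in
$H^{k+1}$.
\end{proof}

\section{Recovering waves from a single field}\label{sec:filter}

The following lemma is the perturbation step in
Proposition~\ref{prop:local}.

\begin{lemma}[Polynomial filtering]\label{lem:filter}
Let $X,v\in\calV$, let $R$ be a stress with compact support in $U_X$, and
let $k>n/2$ and $\varepsilon>0$.  There is $g\in\calV$, supported in $U$ and
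with $\|g\|_{H^k}<\varepsilon$, such that $P\diver R$ is within
$H^k$-distance $\varepsilon$ of each of the cones
$$
  \calQ\bigl(\calK(X+g,X+g)\bigr)
  \qquad\text{and}\qquad
  \calQ\bigl(\calK(X,v+g)\bigr).
$$
\end{lemma}

\begin{proof}
Cover $U_X$ by coordinate patches in which $X=\partial/\partial x_1$, and
apply Lemma~\ref{lem:stress} with the constant fields $Y$ that are not
parallel to $X$.  We obtain fields $a_j=\chi_jY_j$, $1\le j\le l$, such that
$$
  \Bigl\|P\diver R-\sum_{j=1}^lP\diver(a_j\otimes a_j)\Bigr\|_{H^k}<\varepsilon .
$$
In the patch of $a_j$ choose a linear function $\varphi_j$ with
$$
  Y_j\varphi_j=0,\qquad X\varphi_j=j .
$$
Let $w_j$ be the wave $w^-_\lambda$ that \eqref{eq:wpm} associates with
$(\varphi_j,a_j)$.  Fix an integer $N>2k+2$ and put
$$
  h=\sum_j\Re w_j,
  \qquad
  g=\lambda^{-N}h .
$$
Then $g\to0$ in $H^k$ as $\lambda\to\infty$.  Set
$$
  D=\lambda^{-1}T_X,
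  \qquad
  \widetilde D=\lambda^{-1}T_{X+g}=D+\lambda^{-N}\,\lambda^{-1}T_h .
$$
Since $\|h\|_{C^p}\le C_p\lambda^p$ for all $p$, the operators $D$ and
$\lambda^{-1}T_h$ preserve each class $O(\lambda^{-m})$.

We first amplify $h$.  Expand
$$
  y=\lambda^N\widetilde D^{2N}(X+g)\in\calK(X+g,X+g)
$$
according to the number of occurrences of $h$.  The term without $h$ is
$\lambda^{-N}T_X^{2N}X=O(\lambda^{-N})$.  The terms containing $h$ at least
twice are also $O(\lambda^{-N})$.  By the symmetry of $B$, the terms linear
in $h$ add up to
$$
  D^{2N}h+\sum_{p=0}^{2N-1}\lambda^{-p}D^{2N-1-p}
  \bigl(\lambda^{-1}T_{X_p}h\bigr),
  \qquad X_p=T_X^pX .
$$
The summand with $p=0$ is another copy of $D^{2N}h$.
Lemma~\ref{lem:waves}(i) now gives
$$
  y=\sum_j\bigl(\widetilde w_j+\overline{\widetilde w_j}\bigr)+O(\lambda^{-N}),
$$
where $\widetilde w_j$ is a wave with phase $\varphi_j$ and amplitude
$(ij)^{2N}a_j$.

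Next we separate the summands.  The operator $D-ij$ takes a wave with phase
$\varphi_j$ to $\lambda^{-1}$ times such a wave.  Hence
$$
  (D-ij)^N\widetilde w_j=O(\lambda^{-N}),
  \qquad
  (D+ij)^N\overline{\widetilde w_j}=O(\lambda^{-N}).
$$
Choose a complex polynomial $q_j$ that is congruent to $(ij)^{-2N}$ modulo
$(z-ij)^N$ and vanishes to order $N$ at the other points of
$\{\pm i,\ldots,\pm il\}$.  Then
$$
  z_j=q_j(\widetilde D)y
  =q_j(D)y+O(\lambda^{-N})
  =(ij)^{-2N}\widetilde w_j+O(\lambda^{-N}).
$$
The real and imaginary parts of $z_j$ lie in $\calK(X+g,X+g)$.  By
Lemma~\ref{lem:waves}(iii), the first cone has the required property for all
large $\lambda$.

For the second cone take
$y=2\lambda^ND^{2N}(v+g)=2D^{2N}h+O(\lambda^{-N})$ and $z_j=q_j(D)y$.  The
same argument applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Take a countable basis of balls in $U$, and for each ball a countable
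$C^\infty$-dense set of stresses with compact support in it.  Fix one of
these stresses $R$ and an integer $k>n/2$.  Consider the set of $f\in\calE$
for which $P\diver R$ has $H^k$-distance less than $1/k$ from
$\calQ(\calK(Pf,Pf))$.  It is open, since each $T_{Pf}^pPf$ depends
continuously on $f$.  By Lemma~\ref{lem:filter}, applied with arbitrarily
large Sobolev index, its closure contains the open set of those $f$ for
which $Pf$ has no zero on $\supp R$.

Consequently, for generic $f$ and $X=Pf$, the cone $\calQ(\calK(X,X))$
contains $P\diver R$ for each of the chosen stresses supported in $U_X$.
Taking limits and using a partition of unity proves (a).  Part (b) follows
in the same way from the second assertion of Lemma~\ref{lem:filter}.
\end{proof}

\section{From forces to fast motions}\label{sec:fast}

Fix the forces $f_j$ and the viscosity $\nu\ge0$.  All limits in this
section are justified by the stability of smooth solutions of
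\begin{equation}\label{eq:general}
  \partial_ty+\alpha B(y,y)+2B(\zeta,y)=\beta Ly+F .
\end{equation}
The data are $\alpha\in\R$, $\beta\ge0$, $y(0)\in\calV$, and piecewise
continuous paths $\zeta,F$ in $\calV$, with the topology of uniform
convergence.  On a fixed compact time interval, the data that admit a
solution continuous with values in $\calV$ form an open set, and the
solution depends continuously on them.  Indeed, for $k>n/2+1$ the difference
$d$ between a perturbed solution and a given one satisfies the energy
inequality
$$
  \frac{d}{dt}\|d\|_{H^k}\le C\bigl(\|d\|_{H^k}+\|d\|_{H^k}^2\bigr)+o(1),
$$
and a solution remains smooth for as long as this norm is bounded; see
\cite[Ch.~17]{TaylorPDE}.

A \emph{state} is a pair $(\Phi,u)\in\SDiff_0(M)\times\calV$.  Fix a metric
that induces the $C^\infty$ topology on states.  Let $\Psi_s$ be a jointly
continuous family of maps of the state space, with $s$ in a closed subset of
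a Euclidean space.  We call the family \emph{fast} if the following holds
for every compact set of pairs $(s,z)$ and every $\varepsilon>0$.  There are
a time $\tau<\varepsilon$ and controls $c^s$ on $[0,\tau]$ that lead from $z$
to within $\varepsilon$ of $\Psi_s(z)$, through smooth solutions, for all
$(s,z)$ in the compact set.  We require $c^s$ to be a step function on a
fixed partition, with values continuous in $s$.

Compositions of fast families are fast.  To see this, choose the controls
for the last factor first.  By stability they work on a neighborhood of the
relevant compact set, and the preceding factor can then be approximated well
enough to land in that neighborhood.  For the same reason, a family is fast
if on each compact set it is a uniform limit of finite compositions of fast
families and unforced evolutions, with total duration tending to zero.

Let $\calC$ be the set of $v\in\calV$ for which the family of translations
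$$
  (\Phi,u)\longmapsto(\Phi,u+sv),\qquad s\ge0,
$$
is fast.  It is a closed convex cone.  Put
$$
  \calF=\calC\cap(-\calC),
  \qquad
  \calS=\{X\in\calF:B(X,X)\in\calF\}.
$$
Thus $\calF$ is a closed subspace.  The elements of $\calS$ are the
velocities that can be both created and held steady.

\begin{lemma}\label{lem:fast}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item
$Pf_j\in\calF$ for every $j$.
\item
$-\calQ(\calF)\subset\calC$.  In particular, every linear subspace of
$\calQ(\calF)$ lies in $\calF$.
\item
Let $X\in\calS$.  Let $y$ solve $y'=-T_Xy+\nu LX$ with $y(0)=u$.  Then the
one-parameter group
$$
  \Psi^X_s(\Phi,u)=\bigl(\exp(sX)\circ\Phi,\;y(s)\bigr),\qquad s\in\R,
$$
is fast.  Moreover, $\calF$ is invariant under $e^{-sT_X}$ and under $T_X$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we act for a time $\delta$, rescale that time interval to
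$[0,1]$, and let $\delta\to0$.

For (i), use the control $c_j=\pm s/\delta$.  The rescaled velocity solves
$y'+\delta B(y,y)=\delta\nu Ly\pm sPf_j$, and the particles move with the
field $\delta y$.

For (ii), let $v\in\calF$.  Translate by $\sqrt{s/\delta}\,v$, evolve
without force for time $\delta$, and translate back.  Writing the velocity
as $\sqrt{s/\delta}\,v+y(t/\delta)$, we find
$$
  y'+\delta B(y,y)+2B(\sqrt{s\delta}\,v,y)
  =\delta\nu Ly+\sqrt{s\delta}\,\nu Lv-sB(v,v).
$$
So $y(1)\to u-sB(v,v)$.  The particles move with the field
$\sqrt{s\delta}\,v+\delta y$, which tends to zero.

For (iii), translate by $sX/\delta$, evolve for time $\delta$ under the force
$F=s^2\delta^{-2}B(X,X)$, and translate back.  Writing the velocity as
$sX/\delta+\widetilde y(t/\delta)$ gives
$$
  \widetilde y\,'+\delta B(\widetilde y,\widetilde y)+sT_X\widetilde y
  =\delta\nu L\widetilde y+s\nu LX ,
$$
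and the particles move with $sX+\delta\widetilde y$.  The limit is
$\Psi_s^X$.  It remains to realize the force $F$ for fixed $\delta$.  Write
the forced velocity as $\zeta+z$ with $\zeta(t)=tF$.  Then
$$
  \partial_tz+B(\zeta+z,\zeta+z)=\nu L(\zeta+z),
$$
which has the form \eqref{eq:general}.  By stability we may replace $tF$ by
a nearby step function with values in $\R F$.  The resulting motion
alternates unforced evolutions with translations by multiples of $B(X,X)$,
and these translations are fast.

Finally, conjugating the translation by $v$ with $\Psi_s^X$ gives the
translation by $e^{-sT_X}v$.  Thus $\calF$ is invariant under $e^{-sT_X}$.
Since $\calF$ is closed, we may differentiate at $s=0$.
\end{proof}

\section{From a ball to the whole manifold}\label{sec:global}

Let $\Omega$ be the union of the open sets $V$ with $\calR_V\subset\calF$.
Every $\psi$ in the annihilator $\calF^\perp$ is a Killing field on
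$\Omega$.  If $\Omega=M$, the Hahn--Banach theorem gives
$\calV_0\subset\calF$.  Our task is therefore to show that the closed set
$$
  Z=M\setminus\Omega
$$
is empty.

\begin{lemma}[Transport of stresses]\label{lem:transport}
The flow of every $X\in\calS$ preserves $\Omega$.  If $\Omega$ and $Z$ are
both nonempty, there are $x\in Z$ and $0\ne\xi\in T_xM$ such that
$\langle\xi,X(x)\rangle=0$ for all $X\in\calS$.
\end{lemma}

\begin{proof}
Fix $t$, and let $(\varphi',a')$ be admissible with $a'$ supported in
$\Omega'=\exp(tX)\Omega$.  Apply $e^{tT_X}$ to a divergence-free wave with
this phase and amplitude.  By Lemma~\ref{lem:waves}(ii), the result has an
admissible phase and amplitude $(\varphi,a)$, with $a$ supported in
$\Omega$.  Form $w_\lambda^+$ from $(\varphi,a)$ as in \eqref{eq:wpm}.  The
real and imaginary parts of $Pw_\lambda^+$ lie in
$\calR_\Omega\subset\calF$.  By Lemma~\ref{lem:fast}(iii), those of
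$e^{-tT_X}Pw^+_\lambda$ lie in $\calF$ as well.  This last family is a wave
with phase $\varphi'$ and amplitude $a'$, so Lemma~\ref{lem:waves}(iii)
gives
$$
  P\diver(a'\otimes a')\in\calQ(\calF).
$$
Every field $\chi Y$ in Lemma~\ref{lem:stress} is admissible for a linear
phase.  Hence $\calR_{\Omega'}\subset\calQ(\calF)$, and
Lemma~\ref{lem:fast}(ii) gives $\Omega'\subset\Omega$.

For the second statement, take $x'\in\Omega$ close to $Z$ and a point
$x\in Z$ nearest to $x'$.  The orbit of $x$ under any $X\in\calS$ stays in
$Z$, so its distance from $x'$ is least at $x$.  Take for $\xi$ the gradient
of that distance at $x$.
\end{proof}

We will move $Z$ with potential flows.  If $X=Pf$, then $dX^\flat=df^\flat$.
The identity $(\nabla_XX)^\flat=\iota_XdX^\flat+\frac12d|X|^2$ gives
\begin{equation}\label{eq:b}
  B(Pf,Pf)=Pb(f),
  \qquad
  b(f)=\bigl(\iota_{Pf}\,df^\flat\bigr)^\sharp .
\end{equation}
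The field $b(f)$ is supported in $\supp f$ and is orthogonal to $\kil$.

For a finite vector-valued measure $m$, put $q_m=\Delta^{-1}\diver m$.  This
is an $L^1$ function, because the gradient of the Green function is
integrable.  It is harmonic off $\supp m$.  If $f$ is supported away from
$\supp m$, then
\begin{equation}\label{eq:potential}
  \langle m,Pf\rangle=-\langle\nabla q_m,f\rangle .
\end{equation}

\begin{lemma}\label{lem:potential}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item
Suppose that $\diver m\ne0$ and that $m$ is supported on a point or on an
arc of volume zero.  Then every nonempty open set supports a smooth field
$f$ with $\langle m,Pf\rangle\ne0$.
\item
If $m=\xi\delta_x$ with $\xi\ne0$, then $\nabla q_m$ is unbounded on
$M\setminus\{x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) fails, \eqref{eq:potential} shows that $q_m$ is constant on an open
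set.  The complement of a point or an arc is connected.  By unique
continuation for harmonic functions, $q_m$ is constant almost everywhere,
and so $\diver m=0$.  If (ii) fails, $q_m$ is bounded and its singularity is
removable.  Again $\diver m=0$, which is false.
\end{proof}

Fix a coordinate ball $U$ with $\overline U\subset\omega$.

\begin{lemma}\label{lem:skeleton}
Let $f$ be a generic smooth field supported in $\overline U$, and let
$X=Pf$.  The zeros of $X$ and the orbits of $X$ that avoid $U$ are contained
in a countable union of submanifolds of codimension at least two.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:potential}(i), the map $f\mapsto Pf(x)$ is onto $T_xM$ for
every $x$.  So the zeros of $X$ are nondegenerate for an open dense set of
$f$.  On $M\setminus U$, the field $X$ agrees to infinite order with the
gradient of $\theta=-\Delta^{-1}\diver f$.  At a zero in $M\setminus U$, the
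derivative $\nabla X$ is therefore symmetric, invertible and trace-free.
Such a zero is a saddle, with stable and unstable manifolds of dimension at
most $n-1$.  Along a nonconstant orbit $\gamma$ that avoids $U$, the
function $\theta$ increases strictly.  Thus $\gamma$ joins two distinct
saddles $p,p'$, and its closure is an arc.  It suffices to show that,
generically, $W^u(p)$ and $W^s(p')$ are transverse along all such orbits.

Suppose that a nonzero covector at $\gamma(0)$ annihilates both tangent
spaces, and let $\xi(t)$ be its transport by the flow.  Then $\xi(t)$
annihilates $\dot\gamma(t)$ and decays exponentially as $t\to\pm\infty$.
When $f$ varies in the direction $f'$, the first variation of the gap
between the two manifolds, measured by $\xi(0)$, is the Melnikov integral
$$
  \int_{-\infty}^\infty\xi(t)\bigl(Pf'(\gamma(t))\bigr)\,dt
  =\langle m,Pf'\rangle .
$$
Here $m$ is a nonzero finite measure on $\gamma$ with values normal to
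$\gamma$, so $\diver m\ne0$.  By Lemma~\ref{lem:potential}(i), the integral
is nonzero for some $f'$ supported in $U$.  The intersection is thus
transverse once $f$ is counted among the variables.

We finish as in the Kupka--Smale theorem.  Fix compact discs in $W^u(p)$ and
$W^s(p')$, and continue them to nearby $f$.  Their intersection points whose
orbits avoid $U$ form a compact set that varies upper semicontinuously with
$f$.  Transversality at these points is therefore an open condition.  It is
dense by Sard's theorem, applied to a finite-dimensional family of
variations.  Now exhaust the two manifolds by discs.
\end{proof}

\subsection*{An arbitrary manifold}

Choose $f$ supported in $\overline U$ and satisfying both
Proposition~\ref{prop:local}(a) and Lemma~\ref{lem:skeleton}.  The two
forces are
$$
  f_1=f,\qquad f_2=b(f).
$$
This choice does not involve $\nu$.  By \eqref{eq:b} and
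Lemma~\ref{lem:fast}(i), the field $X=Pf$ belongs to $\calS$.
Lemma~\ref{lem:fast}(iii) gives $\calK(X,X)\subset\calF$.  Then
Proposition~\ref{prop:local}(a) and Lemma~\ref{lem:fast}(ii) give
$U_X\subset\Omega$.  By Lemma~\ref{lem:transport}, $Z$ consists of zeros of
$X$ and of orbits that avoid $U$.  So Lemma~\ref{lem:skeleton} applies to
$Z$.  In particular $\Omega$ is dense, and every smooth path with endpoints
in $\Omega$ is a $C^1$ limit of paths in $\Omega$ with the same endpoints.

It follows that every Killing field $K$ on $\Omega$ extends to $M$.  Indeed,
Killing fields correspond, through $K\mapsto(K,\nabla K)$, to the parallel
sections of a smooth connection on $TM\oplus\mathfrak{so}(TM)$
\cite{Kostant}.  The value of $(K,\nabla K)$ at a base point is fixed by the
holonomy of loops in $\Omega$, and hence by the holonomy of all loops.  It
therefore defines a global parallel section, which agrees with
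$(K,\nabla K)$ on the connected set $\Omega$.

Every $\psi\in\calF^\perp$ thus agrees on $\Omega$ with an element of
$\kil$.  Consequently $Pf'\in\calF$ whenever $f'$ has compact support in
$\Omega$ and is orthogonal to $\kil$.  The field $b(f')$ has the same two
properties, so in fact $Pf'\in\calS$.

Suppose that $Z\ne\emptyset$.  Take $x$ and $\xi$ from
Lemma~\ref{lem:transport}, and put $m=\xi\delta_x$.  By
\eqref{eq:potential}, $\nabla q_m$ is orthogonal to all the fields $f'$ just
described.  It therefore agrees on $\Omega$ with an element of $\kil$.
Since $\Omega$ is dense, this contradicts Lemma~\ref{lem:potential}(ii).
The first assertion of Proposition~\ref{prop:global} follows.

\subsection*{Divergence-free forces on the torus}

Let $M=\T^n$ with $n=2$ or $3$, and let $U$ be a small round ball.  There is
a nonzero $X\in\calV$, supported in $U$, with $B(X,X)=0$.  For $n=2$ take a
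radially symmetric vortex.  For $n=3$ take a rescaled copy of Gavrilov's
smooth compactly supported steady Euler flow \cite{Gavrilov}.  Put $f_1=X$,
and let $f_2$ be a divergence-free field supported in $\overline U$ that
satisfies Proposition~\ref{prop:local}(b).  Both fields have mean zero.  We
have $X\in\calS$ and $\calK(X,f_2)\subset\calF$, so $U_X\subset\Omega$ as
before.

Choose a round ball $V\subset\Omega$, and let $\Sigma$ be the group of order
$2^n$ generated by the coordinate reflections through its center.  The
average over $\Sigma$ of any Euclidean Killing field is zero.  Let
$v=P\diver R\in\calR_V$.  The field $\sum_{\sigma\in\Sigma}\sigma_*b(\diver R)$
is $\Sigma$-invariant and supported in $V$.  It is therefore orthogonal to
the Killing fields of $V$, and hence to $\calF^\perp$.  By \eqref{eq:b},
$$
  \sum_{\sigma\in\Sigma}B(\sigma_*v,\sigma_*v)\in\calF .
$$
Every summand lies in $-\calC$, so every summand lies in $\calF$.  Thus
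$\calR_V\subset\calS$.

If $Z\ne\emptyset$, take $m=\xi\delta_x$ as above.  Now
\eqref{eq:potential} says that the Hessian of $q_m$ vanishes on $V$.  By
analyticity it vanishes on $\T^n\setminus\{x\}$, which contradicts
Lemma~\ref{lem:potential}(ii).  This completes the proof of
Proposition~\ref{prop:global}.

\section{From velocities to diffeomorphisms}\label{sec:diffeo}

Take the forces of Proposition~\ref{prop:global}.  Since $B$ has values in
$\calV_0$, we have $\calV_0\subset\calS$.  By Lemma~\ref{lem:fast}(iii), the
particles can be moved along the flow of any field in $\calV_0$.

\begin{lemma}\label{lem:group}
Every element of $\calG$ is a $C^\infty$ limit of finite products of maps
$\exp X$ with $X\in\calV_0$.
\end{lemma}

\begin{proof}
By the Lie--Trotter and commutator formulas and time slicing, these products
approximate the time-one map of every smooth time-dependent field in the Lie
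algebra generated by $\calV_0$; see \cite[Section~7]{DeTurck}.  This algebra
contains $\calV_0$, so it is the orthogonal complement in $\calV$ of a
subspace of $\kil$.  We must show that every $K$ in that subspace is
parallel.

For $v,w\in\calV_0$,
$$
  0=\int_M\langle K,[v,w]\rangle=-\int_MdK^\flat(v,w).
$$
Thus $P(\iota_vdK^\flat)^\sharp\in\kil$ for $v\in\calV_0$, and the
differential operator $v\mapsto d\iota_vdK^\flat=\mathcal L_vdK^\flat$ has
finite rank on $\calV$.  It must then vanish.  Otherwise, cutting off a
local potential of $v$ in disjoint balls would give infinitely many
independent values.  So $dK^\flat$ is invariant under all divergence-free
fields.  For $n\ge3$ this forces $dK^\flat=0$.  For $n=2$ it makes
$dK^\flat$ a constant multiple of the area form, and the constant is zero by
Stokes' theorem.  A Killing field with $dK^\flat=0$ is parallel.
\end{proof}

\subsection*{Proof of the main theorem}

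By Lemma~\ref{lem:group} we may assume that $\Theta$ is a finite product of
maps $\exp X$ with $X\in\calV_0$.  The corresponding product of the maps
$\Psi_1^X$ takes $(\id,0)$ to a state $(\Theta,u')$ with $u'\in\calV_0$.
Follow it by the translation by $u_1-u'+s$, where $s\in E$ and
$\|s\|_{L^2}\le r$.  Choose $r>0$ so small that all the states
$(\Theta,u_1+s)$ lie in the interior of $\calN$.

This family is fast.  Hence there are controls $c^s$ of duration
$\tau<t_1/2$ that lead from $(\id,0)$ into the interior of $\calN$, with
final velocity at $L^2$-distance less than $r$ from $u_1+s$.  By stability
they do the same from every state in a neighborhood $\calN_1$ of $(\id,0)$.
Since $(\id,0)$ is an equilibrium, it has a neighborhood $\calN_2$ from
which the unforced evolution stays in $\calN_1$ for time $t_1$.

Because $u_0\in\calF$, we can steer $(\id,u_0)$ into $\calN_2$ in time less
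than $t_1/2$.  Wait until time $t_1-\tau$, and then apply $c^s$.  The final
state lies in $\calN$, and its velocity $u^s$ is continuous in $s$.  If $\pi$
is the orthogonal projection onto $E$, then $s\mapsto s-\pi(u^s-u_1)$ maps
the ball of radius $r$ into itself.  Brouwer's theorem gives $s$ with
$\pi(u^s-u_1)=0$.  This proves (a) and (b).

For (c), add the forces $\chi K_j$, where the $K_j$ form a basis of $\kil$
and $\chi\ge0$ is a nonzero smooth function supported in $\omega$.  A Killing
field that vanishes on an open set is zero, so the matrix
$\int\chi\langle K_i,K_j\rangle$ is invertible.  Hence $\calF=\calV$, and
the same argument applies.  This completes the proof of
Theorem~\ref{thm:main}.

\section{The two-torus: one random force}\label{sec:noise}

Let $f\ne0$ be a divergence-free field supported in $\overline U$ that
satisfies Proposition~\ref{prop:local}(a), and fix $\nu>0$.
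Equation~\eqref{eq:SNS} is solved for each continuous path $W$ by writing
$$
  u=z+Wf,
  \qquad
  \partial_tz=F(u),
  \qquad
  F(u)=\nu\Delta u-B(u,u).
$$
For $t>0$ the solution is smooth in space and $z$ is $C^1$ in time.  For
this and for the existence of a stationary measure, see
\cite[Ch.~2]{KuksinShirikyan}.

Let $J_{s,t}$ and $J^{(2)}_{s,t}$ be the first two derivatives of the map
$u(s)\mapsto u(t)$ on $H$.  The derivative of $u(1)$ with respect to the
noise is
$$
  A:L^2(0,1)\longrightarrow H,
  \qquad
  Ah=\int_0^1h(s)\,J_{s,1}f\,ds .
$$

\begin{lemma}\label{lem:range}
If $W$ is not $C^1$ on any interval, then $A$ has dense range for every
$u_0\in H$.
\end{lemma}

\begin{proof}
Let $\ell\in H^*$ annihilate the range.  Represent $\ell\circ J_{t,1}$,
through the $L^2$ pairing, by a mean-zero divergence-free field $\psi(t)$.
For $0<t<1$ this field is smooth in space, $C^1$ in time, and orthogonal to
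$f$.  It solves $\partial_t\psi=-DF(u)^*\psi$.  After lifting to $\R^2$,
this equation reads
\begin{equation}\label{eq:adjoint}
  \partial_t\psi+\nu\Delta\psi+2(\Def\psi)u=\nabla p .
\end{equation}

Continuous polynomial maps $\calV_0\to\calV_0$ form a Lie algebra under
$[Y,Y']=DY'\,Y-DY\,Y'$.  Let $\mathcal I$ consist of those $Y$ for which
$\langle\psi(t),Y(u(t))\rangle=0$ on $(0,1)$.  It contains the constant map
$f$.  For $Y\in\mathcal I$, the function
$$
  g(t,s)=\bigl\langle\psi(t),Y(z(t)+sf)\bigr\rangle
$$
is a polynomial in $s$ with $C^1$ coefficients, and it vanishes on the graph
of $W$.  So does $\partial_sg$, since otherwise the implicit function theorem
would make $W$ of class $C^1$ on an interval.  Repeating this argument shows
that $g$ vanishes identically.  Evaluating $\partial_sg$ and $\partial_tg$ on
the graph of $W$ gives $[f,Y]\in\mathcal I$ and $[F,Y]\in\mathcal I$.

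By the Jacobi identity, $\mathcal I$ contains the ideal generated by $f$ in
the Lie algebra generated by $f$ and $F$.  For constant maps $v,v'$ we have
$[v,[v',F]]=-2B(v,v')$, so the constants in this ideal are closed under $B$.
Thus $\psi(t)$ annihilates $\calQ(\calK(f,f))$.  By
Proposition~\ref{prop:local}(a), it agrees on a fixed disc $V\subset U_f$
with a Euclidean Killing field $K(t)$.

On $V$, equation \eqref{eq:adjoint} says that $\partial_tK$ is a gradient.
Hence $\partial_tK$ is constant in space, and it is a gradient on all of
$\R^2$.  So $\psi'=\psi-K$ solves \eqref{eq:adjoint} on $(0,1)\times\R^2$,
with another pressure, and vanishes on $(0,1)\times V$.  Modulo a gradient,
$2(\Def\psi')u$ equals $\nabla_u\psi'-(\nabla u)^T\psi'$.

We now use the unique continuation theorem of Fabre and Lebeau
\cite{FabreLebeau}, in the form proved by Fabre \cite{Fabre}.  It applies in
particular to divergence-free solutions of
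$$
  \partial_tw-\nu\Delta w+\nabla_aw+cw+\nabla p=0
$$
on the product of an interval $I$ and a connected domain, when the solution,
the vector field $a$ and the matrix $c$ are continuous in time and smooth in
space.  It states that a solution vanishing on $I\times V$, with $V$ open and
nonempty, vanishes identically.  Reversing time, we obtain $\psi=K$ on
$\R^2$.  Since $\psi$ is periodic with mean zero, $\psi=0$.  Letting $t\to1$
gives $\ell=0$.
\end{proof}

The rest of the proof follows the method of Hairer and Mattingly
\cite{HM2006,HM2008}, with compactness in place of their quantitative bound
on $AA^*$.  Fix a small $\eta>0$ and put
$$
  \Lambda(u)=e^{\eta|u|^2},
  \qquad
  \calJ=1+\sup_{0\le s\le t\le1}\bigl(\|J_{s,t}\|+\|J_{s,t}^{(2)}\|\bigr).
$$
For $0\le t\le1$ and all $p,\varepsilon>0$ we have the standard bounds
\begin{equation}\label{eq:apriori}
  \bigl(\E\,\Lambda(u(t))^2\bigr)^{1/2}\le C\Lambda(u_0)^{e^{-\nu t}},
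  \qquad
  \E\,\calJ^p\le C_{p,\varepsilon}\Lambda(u_0)^\varepsilon .
\end{equation}
See \cite[Lemma~4.10]{HM2006}.  Their proof applies to any smooth $f$.  It
combines It\^o's formula for $|u|^2$ and the exponential martingale
inequality with the pathwise energy estimate
$\calJ\le C_\varepsilon\exp\bigl(\varepsilon\int_0^1\|\nabla\curl u\|_{L^2}^2\,dt\bigr)$.

We also use parabolic smoothing.  For fixed $W$, weak convergence of $u_0$ in
$H$ implies convergence in $L^2$, and hence convergence of the solutions in
$C^\infty$, uniformly on each interval $[s,1]$ with $s>0$.  Also $\calJ$ is
bounded on balls of $H$.  Thus $u(1)$, $J_{1/2,1}$ and $A$ are norm-continuous
functions of $u_0$ on each closed ball of $H$ with its compact weak topology.
The operator $J_{1/2,1}$ is compact.

Let $\calP\phi(u_0)=\E\,\phi(u(1))$, and put
$$
  \|\phi\|_\Lambda=\sup\frac{|\phi|}{\Lambda},
  \qquad
  [\phi]=\sup\frac{\|D\phi\|}{\Lambda}.
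$$
Let $\mathcal B$ be the Banach space of complex $C^1$ functions on $H$ for
which both quantities are finite.

\begin{lemma}\label{lem:gradient}
There is $C$ such that $[\calP\phi]\le\frac12[\phi]+C\|\phi\|_\Lambda$ for
all $\phi\in\mathcal B$.
\end{lemma}

\begin{proof}
For $\beta>0$ and a unit vector $\xi\in H$ put
$$
  R_\beta=\beta(AA^*+\beta)^{-1},
  \qquad
  h=A^*(AA^*+\beta)^{-1}J_{0,1}\xi .
$$
Then $J_{0,1}\xi=R_\beta J_{0,1}\xi+Ah$.  Malliavin's integration by parts
gives
\begin{equation}\label{eq:ibp}
  D\calP\phi(u_0)\xi
  =\E\bigl[D\phi(u(1))R_\beta J_{0,1}\xi\bigr]
  +\E\bigl[\phi(u(1))\,\delta(h)\bigr],
\end{equation}
where $\delta(h)$ is the Skorokhod integral.  The Malliavin derivative
$\mathcal D_rJ_{s,1}v$ equals $J^{(2)}_{r,1}(f,J_{s,r}v)$ for $r\ge s$ and
$J^{(2)}_{s,1}(J_{r,s}f,v)$ for $r\le s$.  So $\|h\|$ and
$\|\mathcal D_rh\|$ are bounded by $C_\beta$ times a fixed power of $\calJ$.
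Since
$$
  \E\,\delta(h)^2\le\E\|h\|^2+\E\int_0^1\|\mathcal D_rh\|^2\,dr,
$$
the bounds \eqref{eq:apriori} show that the last term of \eqref{eq:ibp} is at
most $C_\beta\|\phi\|_\Lambda\Lambda(u_0)$.

The first term is at most
$$
  C[\phi]\,\Lambda(u_0)^{e^{-\nu}}\bigl(\E\|R_\beta J_{0,1}\|^2\bigr)^{1/2}.
$$
Since $\|R_\beta\|\le1$, this is less than $\frac12[\phi]\Lambda(u_0)$
outside a ball that does not depend on $\beta$.  For almost every $W$,
Lemma~\ref{lem:range} shows that $R_\beta$ decreases strongly to zero as
$\beta\downarrow0$, for every $u_0$.  Since $J_{1/2,1}$ is compact,
$\|R_\beta^{1/2}J_{1/2,1}\|$ decreases to zero.  By Dini's theorem, so does
its supremum $r_\beta(W)$ over the ball.  On the ball we have
$$
  \|R_\beta J_{0,1}\|\le\min\{1,r_\beta(W)\}\,\calJ .
$$
The Cauchy--Schwarz inequality and dominated convergence now give the
required bound there for small $\beta$.
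\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
By \eqref{eq:apriori}, $\calP\Lambda\le\frac12\Lambda+C$.  Together with
Lemma~\ref{lem:gradient}, this shows that the powers of $\calP$ are bounded
on $\mathcal B$.

The image under $\calP$ of the unit ball of $\mathcal B$ is totally bounded
for $\|\cdot\|_\Lambda$.  Indeed, $|\calP\phi|/\Lambda$ is uniformly small
outside a large ball, by \eqref{eq:apriori}.  On that ball the functions
$\calP\phi$ are equicontinuous for the weak topology, by smoothing,
\eqref{eq:apriori}, and the inequality
$$
  |\phi(v)-\phi(v')|\le\min\{1,|v-v'|\}\bigl(\Lambda(v)+\Lambda(v')\bigr).
$$
By Hennion's theorem \cite{Hennion}, this total boundedness and the
inequality of Lemma~\ref{lem:gradient} imply that the essential spectral
radius of $\calP$ is at most $1/2$.

Suppose that $\calP\phi=\zeta\phi$ with $|\zeta|=1$.  Then
$|\phi|\le C\calP^k\Lambda$ for all $k$, so $\phi$ is bounded.  The bounded
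martingale $\zeta^{-k}\phi(u(k))$ converges almost surely.  Because
$\calP\Lambda\le\frac12\Lambda+C$, the chain $u(k)$ returns infinitely often
to a fixed ball.  Unforced solutions decay to zero, uniformly on that ball,
and the increments of $W$ are uniformly small on any given interval with
positive probability.  So almost surely there is a sequence of times $k$
along which both $u(k)$ and $u(k+1)$ tend to zero.  If $\zeta\ne1$, it
follows that $\phi(0)=0$ and that the martingale has limit zero, so
$\phi=0$.  If $\zeta=1$, the limit is $\phi(0)$, so $\phi$ is constant.

Thus $\calP^k$ converges exponentially fast on $\mathcal B$ to a projection
$\phi\mapsto c(\phi)$ onto the constants.  For bounded $\phi\in\mathcal B$,
every stationary measure has $\int\phi\,d\mu=c(\phi)$, so $\mu$ is unique.
The first bound in \eqref{eq:apriori} extends the convergence from integer
times to all times.
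\end{proof}

\section{Related work}\label{sec:related}

The kinematic problem, in which the velocity itself is prescribed, is
treated by DeTurck \cite{DeTurck} on spheres, by Jiang and Chen
\cite{JiangChen} for the full diffeomorphism group of compact homogeneous
spaces, and by Agrachev and Kazandjian \cite{AgrachevKazandjian} on tori.
Packing several fields into one and separating them spectrally is a device
used in \cite{DeTurck}.  Lemma~\ref{lem:filter} is an asymptotic version of
it that needs no symmetry.

Control by finitely many forces is due to Agrachev and Sarychev
\cite{AS2006,AS2008}, who treated $\T^2$, $S^2$ and certain other surfaces.
Shirikyan \cite{Shirikyan2006} treated $\T^3$, and Nersesyan
\cite{Nersesyan} controlled the particles there together with the velocity.
The forces in these works are not localized.  Parts (i) and (ii) of
Lemma~\ref{lem:fast} are their saturation mechanism, in a form close to that
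of Glatt-Holtz, Herzog and Mattingly \cite{GHM}.

For arbitrary forces supported in an open set, Coron and Fursikov
\cite{CoronFursikov} and Fursikov and Imanuvilov \cite{FursikovImanuvilov}
proved exact controllability to trajectories, on closed surfaces and on tori
respectively.  Their conclusion about the velocity is exact, but their
control space is infinite-dimensional.  Carrying the fluid through the
control region by a fast potential flow is the idea of Coron's return method
\cite{Coron}, on which Lemma~\ref{lem:fast}(iii) is modeled.  Toward
Agrachev's question, Nersesyan and Rissel \cite{NersesyanRissel} obtained
controls on $\T^2$ that are supported in special regions and have a
degenerate, but not finite-dimensional, structure.  Rissel \cite{Rissel}
obtained localized finite-dimensional controls for the Boussinesq system on
$\T^2$.

Equation~\eqref{eq:amp} is the amplitude equation of short-wave stability
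theory \cite{FriedlanderVishik,LifschitzHameiri}.  The production of a
prescribed stress by oscillations is familiar from the convex integration of
De Lellis and Sz\'ekelyhidi \cite{DLS}.

The bracket argument in Lemma~\ref{lem:range} is a one-noise version of that
of Mattingly and Pardoux \cite{MattinglyPardoux}, and the control $h$ in
Lemma~\ref{lem:gradient} is taken from \cite{HM2006}.  Shirikyan
\cite{Shirikyan2015} proved exponential mixing for a bounded noise localized
in space and time, with sufficiently many active modes.  For bounded noises,
Kuksin, Nersesyan and Shirikyan \cite{KNS} showed how to deduce mixing from
density of the range of the linearized operator.

\end{document}
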